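\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\pc}{\mathbb{P}_{\beta_c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\len}{\operatorname{length}}

\begin{document}

\title{Critical exponents for planar long-range percolation\\ beyond the isoperimetric threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\parbox{13cm}{\textbf{Abstract.} We consider long-range percolation on $\Z^2$, in which $x$ and $y$ are joined by an edge with probability $1-e^{-\beta|x-y|^{-2-\alpha}}$. We prove that there is an $\eps>0$ such that for all $1\le\alpha\le 1+\eps$
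\[
\pc(|K_0|\ge n)\asymp n^{-\frac{2-\alpha}{2+\alpha}}\quad\text{and}\quad \pc(0\con x)\asymp |x|^{-2+\alpha},
\]
where $K_0$ is the cluster of the origin. Thus the exponents $\delta$ and $2-\eta$ exist and take their predicted long-range values, and the crossover to short-range behavior in the plane can only occur strictly above $\alpha=1$. These estimates were previously known only for $\alpha<1$, where long edges dominate the boundary of a box. The proof combines a decay estimate for clusters started near a boundary with Jones' traveling salesman theorem, applied to the backbone of a critical cluster.}
\end{center}

\tableofcontents

\section{Introduction}

Let $J:\Z^2\setminus\{0\}\to(0,\infty)$ be an even function and let $\beta\ge0$. In long-range percolation, every pair $\{x,y\}$ of distinct vertices forms an open edge with probability $1-e^{-\beta J(y-x)}$, independently of the other pairs. We write $\p_\beta$ and $\E_\beta$ for the law and the expectation, $x\con y$ if an open path joins $x$ to $y$, and $K_x$ for the cluster of $x$. The critical parameter $\beta_c$ is the infimum of all $\beta$ for which $K_0$ is infinite with positive probability. Throughout the paper we assume that, for some $\alpha>0$ and $\kappa\ge1$,
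\begin{equation}\label{eq:kernel}
J \text{ is invariant under rotation by }\tfrac\pi2,\qquad \kappa^{-1}|x|^{-2-\alpha}\le J(x)\le\kappa|x|^{-2-\alpha}\ \text{ for all }x\neq0 .
\end{equation}
Here $|\cdot|$ is the Euclidean norm. The main example is $J(x)=|x|^{-2-\alpha}$.

For $\alpha<2$ all clusters are finite at $\beta_c$ \cite{berger}. One expects that
\[
\pc(|K_0|\ge n)=n^{-1/\delta+o(1)}\qquad\text{and}\qquad \pc(0\con x)=|x|^{-2+(2-\eta)+o(1)}
\]
for critical exponents $\delta$ and $2-\eta$ that depend only on $\alpha$. A prediction going back to Sak \cite{sak} says that
\begin{equation}\label{eq:sak}
\delta=\frac{2+\alpha}{2-\alpha}\quad\text{and}\quad 2-\eta=\alpha\qquad\text{for }\ \tfrac23<\alpha<\alpha_c,
\end{equation}
and that above the \emph{crossover value} $\alpha_c$ the exponents are those of nearest-neighbor percolation. In the plane the conjectured value is $\alpha_c=\frac{43}{24}$.

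The prediction \eqref{eq:sak} is a theorem for $\alpha<1$. Hutchcroft \cite{sharp} proved $2-\eta\le\alpha$. B\"aumler and Berger \cite{bb} used the isoperimetry of boxes to prove $2-\eta\ge\alpha\wedge1$ and $\delta\ge\frac{2+(\alpha\wedge1)}{2-(\alpha\wedge1)}$. Hutchcroft \cite{pointwise,lrp2} then obtained estimates up to constants for $\alpha<1$. The restriction comes from geometry. For $\alpha<1$, a positive fraction of the open edges that leave a box have length comparable to the size of the box. This fails for $\alpha\ge1$, and for $\alpha>1$ most of these edges have bounded length. For $1\le\alpha<2$ the works above give $1\le2-\eta\le\alpha$ and $3\le\delta\le\frac4{2-\alpha}$, provided the exponents exist. In particular, they do not exclude that the crossover happens already at $\alpha=1$.

\paragraph*{Our results} We show that the long-range regime extends past $\alpha=1$. The number $\eps=\eps(\kappa)>0$ is the same in the following three theorems, and the constants $0<c<C<\infty$ depend only on $\kappa$.

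\begin{theorem}\label{theo:volume}
For every $\kappa\ge1$ there exists $\eps>0$ such that the following holds. If $1\le\alpha\le1+\eps$ and $J$ satisfies \eqref{eq:kernel}, then for all $n\ge1$
\[
c\,n^{-\frac{2-\alpha}{2+\alpha}}\le\pc(|K_0|\ge n)\le C\,n^{-\frac{2-\alpha}{2+\alpha}} .
\]
In particular, $\delta$ exists and equals $\frac{2+\alpha}{2-\alpha}$.
\end{theorem}

\begin{theorem}\label{theo:twopoint}
If $1\le\alpha\le1+\eps$ and $J$ satisfies \eqref{eq:kernel}, then for all $x\ne0$
\[
c\,|x|^{-2+\alpha}\le\pc(0\con x)\le C\,|x|^{-2+\alpha}.
\]
In particular, $2-\eta$ exists and equals $\alpha$.
\end{theorem}

For the kernels $|x|^{-2-\alpha}$ we may take $\kappa=1$, so for this family $\alpha_c>1$. At $\alpha=1$ the theorems hold for every $\kappa$. They give a volume tail of order $n^{-1/3}$ and a two-point function of order $|x|^{-1}$, and they remove the logarithmic loss in the lower bound of \cite{bb}. We do not assume that the kernel is spread out. The value of $\eps$ produced by the proof is very small, and the conjecture $\alpha_c=\frac{43}{24}$ remains open.

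The third result says that long edges are needed on every scale. After the edges of length at least $r$ are deleted, the correlation length is at most of order $r$. Write $\p^{(r)}_\beta$ for the law of this truncated model.

\begin{theorem}\label{theo:cutoff}
If $1\le\alpha\le1+\eps$ and $J$ satisfies \eqref{eq:kernel}, then for all $r\ge1$ and $t\ge0$
\[
\sum_{|x|\ge tr}\p^{(r)}_{\beta_c}(0\con x)\le C\,r^\alpha e^{-ct}.
\]
\end{theorem}

In \cite{lrp2}, the long-range regime is \emph{defined} by the correlation length condition (CL). For $J(x)=|x|^{-2-\alpha}$, let $\tau_r$ be the two-point function at $\beta_c$ of the kernel $(J-r^{-2-\alpha})_+$. Then (CL) asks that $\sum_x|x|^p\tau_r(x)\le C_pr^p\sum_x\tau_r(x)$ for all $p>0$ and $r\ge1$. In the plane this was known for $\alpha<1$, see \cite[Theorem 4.6]{survey}. By Theorem \ref{theo:cutoff} the left-hand side is $O(r^{p+\alpha})$. Moreover $\sum_x\tau_r(x)\ge cr^\alpha$, since the removed weight per vertex is $O(r^{-\alpha})$ and the BK inequality would otherwise give $\E_{\beta_c}|K_0|<\infty$. So (CL) holds for $1\le\alpha\le1+\eps$, and the results that \cite{lrp2} derives from it become unconditional in this range. These include estimates on all $k$-point functions and the subcritical scaling relations.

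All three theorems follow from Proposition \ref{propo:main}, which says that the cluster of the origin inside a box of radius $R$ has expected size at least of order $R^\alpha$. We prove it by considering the first scale at which this expectation falls below $\gamma R^\alpha$, for a small constant $\gamma$. The argument has two steps.

First, the inner endpoint of a short edge that leaves a box lies close to the boundary, so its cluster inside the box is smaller than usual. In Section \ref{sec:boundary} we show that it is smaller by a power of the relative distance to the boundary, with an exponent of order $\gamma$. This improves the isoperimetric argument of \cite{bb} to a lower bound $c\gamma R^\alpha$, which misses a contradiction by a constant factor.

Second, if this bound is sharp up to a constant, then the backbone between two typical connected points has length $O(R)$, even when it is examined over a number of scales of order $1/\gamma$. By Jones' traveling salesman theorem, such a set can rarely bend. In Section \ref{sec:bends} we construct too many bends by joining two independent half-plane clusters with a long edge. To make these two clusters point in different directions, we rotate the half-plane and use a continuity argument. This is a step with no analogue in dimension one.

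\paragraph*{Related work} Mean-field behavior of long-range percolation on $\Z^d$ for $d>\min\{6,3\alpha\}$ was proven for spread-out kernels by the lace expansion \cite{hhs,chensakai}. Non-perturbative results above, at and below the upper critical dimension are surveyed in \cite{survey}. Our theorems concern values of $\alpha$ that are well separated from the mean-field threshold $\frac23$. For kernels with faster decay, continuity of the phase transition was studied recently in \cite{angel,pei}. The value $\frac{43}{24}$ comes from the one-arm exponent of site percolation on the triangular lattice \cite{lsw}. The range of validity of $2-\eta=\alpha$ is still debated in the physics literature; see \cite{liu} for recent simulations of the planar model.

Several ingredients of our proof come from earlier work. Averaging the criterion of Duminil-Copin and Tassion \cite{dct} over the size of a box is the idea of \cite{bb}. The control of large clusters and the bootstrap below $\beta_c$ are from \cite{power}. Section \ref{sec:upper} uses an approximate reversal of a differential inequality of Aizenman and Barsky \cite{ab}, in the spirit of the mean-field differential equations in \cite{lrp2}. The passage from averaged to pointwise bounds follows \cite{pointwise}. The principle that a random curve which bends on many scales must be long appears in \cite{aizburch}, and Jones' theorem was used in this way for the Brownian frontier by Bishop, Jones, Pemantle and Peres \cite{bjpp}. In contrast to \cite{aizburch}, we need no bound on crossing probabilities.

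\section{Proofs}

From now on $\alpha\in[1,\frac32]$. The constants $c,C$ and those implicit in $\lesssim$, $\gtrsim$, $\asymp$ depend only on $\kappa$. It is important that they do not depend on $\alpha$. We write $\p=\pc$, $\E=\E_{\beta_c}$ and $p(e)=1-e^{-\beta_cJ(e)}$. Comparison with a branching process and with nearest-neighbor percolation gives $\beta_c\asymp1$, and hence $p(e)\asymp|e|^{-2-\alpha}$.

Let $\Lambda_r=[-r,r]^2\cap\Z^2$. For $S\subset\Z^2$, we write ``$x\con y$ in $S$'' if there is an open path from $x$ to $y$ with all its vertices in $S$, and $K_x(S)$ for the set of such $y$. For a finite set $S\ni0$ we put
\[
\chi(S)=\E|K_0(S)|\qquad\text{and}\qquad\chi(S,q)=\E|K_0(S)\cap\Lambda_q| .
\]
When a path is regarded as a subset of $\R^2$, its edges are drawn as straight segments. Apart from the Harris and BK inequalities and Russo's formula \cite{grimmett}, we use three known results.

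\begin{theorem}[Duminil-Copin and Tassion \cite{dct}]\label{theo:dct}
One has $\E_\beta|K_0|<\infty$ for $\beta<\beta_c$. For every finite $S\ni0$,
\[
\phi(S):=\sum_{x\in S}\sum_{y\notin S}p(y-x)\,\p(0\con x\text{ in }S)\ge1 .
\]
\end{theorem}

\begin{theorem}[Hutchcroft {\cite[Theorem 2.2]{power}}]\label{theo:tight}
Consider Bernoulli percolation on a countable weighted graph, and let $\Lambda$ be a finite non-empty set of vertices. Let $M=M(\Lambda)$ be the least integer such that $\max_v|K_v\cap\Lambda|\ge M$ has probability at most $e^{-1}$. Then for every vertex $z$ and every $t\ge1$,
\[
\p(|K_z\cap\Lambda|\ge tM)\le e^{1-t/9}\,\p(|K_z\cap\Lambda|\ge M).
\]
\end{theorem}

Integrating this tail bound gives
\begin{equation}\label{eq:moments}
\E|K_z\cap\Lambda|^j\lesssim M^{j-1}\,\E\big[|K_z\cap\Lambda|\wedge M\big]\qquad\text{for }j=1,2,3 .
\end{equation}
With probability at least $e^{-1}$, some cluster has at least $M-1\ge M/2$ points in $\Lambda$. Therefore
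\begin{equation}\label{eq:M}
M^2\lesssim\sum_{x,y\in\Lambda}\p(x\con y)\qquad\text{and}\qquad M\lesssim\sum_{x\in\Lambda}\p(|K_x|\ge M/2).
\end{equation}
We will apply these bounds for $\beta\le\beta_c$, both on $\Z^2$ and inside subsets of $\Z^2$.

For a set $\Gamma\subset\R^2$ and a square $Q$ of side length $s(Q)$, let $w_\Gamma(Q)$ be the width of the narrowest strip containing $\Gamma\cap3Q$. Here $3Q$ is the concentric square of side length $3s(Q)$.

\begin{theorem}[Jones \cite{jones}]\label{theo:jones}
There is an absolute constant $C$ such that every connected finite union of segments $\Gamma\subset\R^2$ satisfies
\[
\sum_{Q\text{ dyadic}}\frac{w_\Gamma(Q)^2}{s(Q)}\le C\len(\Gamma).
\]
\end{theorem}

\subsection{Upper bounds on the cluster size}\label{sec:upper}

Put $\theta=\frac{2-\alpha}{2+\alpha}\in[\frac17,\frac13]$. The second bound in the next lemma is due to Hutchcroft \cite{sharp}, and the first is proven in \cite{lrp2} under (CL). We cannot assume (CL), and we need constants that are uniform in $\alpha$, so we give a direct proof.

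\begin{lemma}\label{lem:upper}
For all $n,r\ge1$ one has $\p(|K_0|\ge n)\lesssim n^{-\theta}$ and $\E|K_0\cap\Lambda_r|\lesssim r^\alpha$.
\end{lemma}

\begin{proof}
Fix $\beta\in[\beta_c/2,\beta_c)$. The function $m(h)=\E_\beta[1-e^{-h|K_0|}]$ is a concave increasing bijection from $[0,\infty)$ to $[0,1)$ with $m'(0)<\infty$. For $f\in(0,1)$ let $F(f)=m^{-1}(f)/f$. Then $F$ is continuous, non-decreasing and bounded away from $0$, and it tends to $\infty$ as $f\to1$. Put
\[
b=\frac1\theta-1=\frac{2\alpha}{2-\alpha}\in[2,6]\qquad\text{and}\qquad\lambda=\inf_{0<f<1}\frac{F(f)}{f^b}>0 .
\]
Then $m(h)\le(h/\lambda)^\theta$, so $\p_\beta(|K_0|\ge n)\le2m(1/n)\le2(\lambda n)^{-\theta}$. For finite $\Lambda$, \eqref{eq:M} gives $M(\Lambda)^{1+\theta}\lesssim\lambda^{-\theta}|\Lambda|$, and \eqref{eq:moments} gives $\E_\beta|K_0\cap\Lambda|\lesssim\lambda^{-\theta}M(\Lambda)^{1-\theta}$. Hence
\begin{equation}\label{eq:taubar}
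\bar\tau(\Lambda):=\frac{\E_\beta|K_0\cap\Lambda|}{|\Lambda|}\lesssim(\lambda|\Lambda|)^{-\frac{2-\alpha}{2}} .
\end{equation}
It suffices to show that $\lambda\gtrsim1$, as both claims then follow by letting $\beta\uparrow\beta_c$. We may assume that $\lambda$ is smaller than a suitable constant.

Choose $f_0$ with $F(f_0)\le2\lambda f_0^b$ and set $t_0=512F(f_0)$. As $t_0$ is small, there is a box $\Lambda=\Lambda_r$ with $|\Lambda|\gtrsim t_0^{-2/\alpha}$ such that $t_0/|\Lambda|\le\beta J(x)$ for all $x\in\Lambda\setminus\{0\}$. By \eqref{eq:taubar},
\begin{equation}\label{eq:taubar2}
\bar\tau(\Lambda)\lesssim\lambda^{-\frac{2-\alpha}2}t_0^{2/b}\lesssim\lambda^{\frac{(2-\alpha)^2}{2\alpha}}f_0^2\le\lambda^{1/12}f_0^2 .
\end{equation}
For $t\in[0,t_0]$, replace the weights $\beta J$ by $\beta J-t\mathbf 1_\Lambda/|\Lambda|$. Let $\mathbf E_t$ be the expectation in this model, and let $m_t(h)=\mathbf E_t[1-e^{-h|K_0|}]$. Let $m_t^A(y)\le m_t(h)$ be the expectation of $1-e^{-h|K_y|}$ after the vertices of $A$ have been removed, with $m_t^A(y)=0$ for $y\in A$. By Russo's formula and translation invariance, for $h>0$,
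\[
-\partial_tm_t=\frac1{|\Lambda|}\sum_{y\in\Lambda}\mathbf E_t\Big[|K_0|e^{-h|K_0|}m_t^{K_0}(y)\Big]=m_t\,\partial_hm_t-\Delta,
\]
where $\Delta\ge0$ is the average over $y\in\Lambda$ of $\mathbf E_t[|K_0|e^{-h|K_0|}(m_t-m_t^{K_0}(y))]$. Using $se^{-s}\le1-e^{-s}$ and then the Harris inequality, we get
\[
h\Delta\le\frac1{|\Lambda|}\sum_{y\in\Lambda}\Big(m_t^2-\mathbf E_t\big[(1-e^{-h|K_0|})(1-e^{-h|K_y|})\mathbf 1_{\{y\notin K_0\}}\big]\Big)\le\bar\tau(\Lambda).
\]
Fix $f\in[f_0/4,1)$. The function $g(t)=m_t(fF(f)+tf)$ satisfies $g(0)=f$ and $g'=(f-g)\partial_hm_t+\Delta$. Since $\partial_hm_t\ge0$ and $F(f)\ge\lambda(f_0/4)^b\gtrsim t_0$, it follows from \eqref{eq:taubar2} that
\[
0\le g(t_0)-f\le\frac{t_0\,\bar\tau(\Lambda)}{fF(f)}\lesssim\lambda^{1/12}f .
\]
In terms of $\psi(s)=t_0m_{t_0}(s)/s$ and $s(f)=f\,(t_0+F(f))$, this reads
\begin{equation}\label{eq:psi}
\frac{t_0}{t_0+F(f)}\le\psi(s(f))\le\frac{t_0}{t_0+F(f)}+C\lambda^{1/12}.
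\end{equation}
The function $\psi$ is convex, because $(1-e^{-sk})/s=\int_0^ke^{-sv}\,dv$. Choose $f_1>f_0$ with $F(f_1)=t_0$. Then $\lambda f_1^b\le t_0\le1024\lambda f_0^b$, so $f_1\le32f_0$. Thus $s(f_0)=(1-a)s(f_0/4)+a\,s(f_1)$ with $a\ge\frac{t_0f_0/2}{2t_0f_1}\ge\frac1{128}$. Convexity and \eqref{eq:psi} give
\[
1-\frac1{512}\le\psi(s(f_0))\le(1-a)+\frac a2+C\lambda^{1/12}\le1-\frac1{256}+C\lambda^{1/12},
\]
and so $\lambda\gtrsim1$.
\end{proof}

\subsection{Clusters started near a boundary}\label{sec:boundary}

We work on the scales $D^k$, where $D\ge100$ is a large integer. It depends only on $\kappa$ and is fixed in this subsection. We also use a small parameter $\gamma>0$, which is fixed last, in Section \ref{sec:final}. Until then \emph{no constant depends on $\gamma$}, and all statements are made for sufficiently small $\gamma$. We put $\nu=\lceil3\log_2(1/\gamma)\rceil$. Our induction hypothesis is that, for some $N\ge0$,
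\begin{equation}\label{eq:hyp}
\chi(\Lambda_{D^k})\ge\gamma D^{\alpha k}\qquad\text{for all }0\le k\le N .
\end{equation}
The next lemma says that if a set has holes on several scales around the origin, then thickening the set increases the expected size of the cluster.

\begin{lemma}\label{lem:gain}
Assume \eqref{eq:hyp}. Let $0\le k\le N-2\nu$ and $\ell=D^{k+2\nu}$. Let $S\ni0$ be a finite set with $|\Lambda_{D^j}\setminus S|\ge\frac1{10}|\Lambda_{D^j}|$ for all $k\le j\le k+2\nu$. Then
\[
\chi(S+\Lambda_{D^{k+3\nu}})\ge\Bigg(1+c\min\Bigg\{1,\ \sum_{j=k}^{k+\nu-1}\frac{\chi(S+\Lambda_\ell,D^j)}{D^{\alpha j}}\Bigg\}\Bigg)\chi(S).
\]
\end{lemma}

\begin{proof}
Write $\chi^+$ for the left-hand side. We may assume that $\chi^+\le2\chi(S)$.

\emph{Step 1: a domain that is stable under shifts.} Let $S_i=S+\Lambda_{8i\ell}$ for $i\ge1$. For $q=D^j$ with $k\le j\le k+2\nu$, the numbers $\chi(S_i,q)$ are non-decreasing in $i$. They lie in $[\gamma q^\alpha,Cq^\alpha]$ by \eqref{eq:hyp} and Lemma \ref{lem:upper}, so they can double at most $\log_2(C/\gamma)<\nu$ times. Hence there is an $i\le4\nu^2$ with $\chi(S_{i+1},q)\le2\chi(S_i,q)$ for all these $q$. Set
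\[
\Omega=S_i+\Lambda_{4\ell},\qquad a(q)=\chi(S_{i+1},q).
\]
For the rest of the proof, all connections and clusters are taken inside $\Omega$, and $\tau(x,y)=\p(x\con y\text{ in }\Omega)$. For $y\in\Lambda_{4\ell}$ we have $y+S_i\subset\Omega\subset y+S_{i+1}$. Also $S_{i+1}\subset S+\Lambda_{D^{k+3\nu}}$. So for $y\in\Lambda_{4\ell}$,
\begin{equation}\label{eq:stable}
\chi(S)\le\sum_z\tau(y,z)\le\chi^+\qquad\text{and}\qquad\frac{a(q)}2\le\sum_{w\in y+\Lambda_q}\tau(y,w)\le a(q).
\end{equation}
If $B,B'\subset\Lambda_{4\ell}$ have $\ell^\infty$-diameter at most $4q$, then
\begin{equation}\label{eq:boxes}
\sum_{x\in B,\,y\in B'}\tau(x,y)=\E\sum_{\text{clusters }K}|K\cap B|\,|K\cap B'|\lesssim q^2a(q).
\end{equation}
Indeed, by subdividing we may assume that the diameters are at most $q$. By the Cauchy--Schwarz inequality we may then assume that $B=B'$, and \eqref{eq:stable} applies.

\emph{Step 2: regular scales.} Let $g_j=D^{-\alpha j}a(D^j)\in[\gamma,C]$. Call $j\in[k,k+2\nu)$ \emph{regular} if $a(D^{j+1})\le D^{7/4}a(D^j)$. If $j$ is not regular, then $g_{j+1}\ge2g_j$. So for each $j\in[k,k+\nu)$ there is a first regular index $j'\ge j$, and $g_j\le2^{j-j'}g_{j'}$. Therefore
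\begin{equation}\label{eq:G}
G:=\sum_{j\text{ regular}}g_j\ge\frac12\sum_{j=k}^{k+\nu-1}g_j\ge\frac12\sum_{j=k}^{k+\nu-1}\frac{\chi(S+\Lambda_\ell,D^j)}{D^{\alpha j}} .
\end{equation}

\emph{Step 3: pivotal edges that end in a hole.} For regular $j$ write $q=D^j$, $Q=D^{j+1}$ and $A_j=\Lambda_Q\setminus(S\cup\Lambda_{Q/10})$. The sets $A_j$ are disjoint, and $|A_j|\ge Q^2/4$. Let $E_j(y)=(y+\Lambda_q)\times(y+A_j)$. For $(w,x)\in E_j(y)$ we have $p(x-w)\asymp Q^{-2-\alpha}$.

For $y\in\Lambda_\ell$ and $z\in\Omega$, let $Z=Z(y,z)$ count the pairs $(w,x)\in\bigcup_{j\text{ regular}}E_j(y)$ with the following property: the edge $\{w,x\}$ is open, and after closing it one has $y\con w$, $x\con z$ and $y\not\con z$. If $Z\ge1$, then $y\con z$, but every open path from $y$ to $z$ visits a vertex outside $y+S$. Thus
\begin{equation}\label{eq:new}
\sum_{y,z}\p(Z\ge1)\le|\Lambda_\ell|\,\big(\chi^+-\chi(S)\big).
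\end{equation}

By the Harris inequality, the pair $(w,x)$ is counted with probability at least
\[
p(x-w)\,\p(y\con w,\ x\con z,\ y\not\con z)\ge p(x-w)\Big(\tau(y,w)\tau(x,z)-\p(y,w,x\in K_z)\Big).
\]
Fix a regular $j$ and sum over $y$, $z$ and $(w,x)\in E_j(y)$. By \eqref{eq:stable}, the sum of $\tau(y,w)\tau(x,z)$ is $\gtrsim\ell^2Q^2a(q)\chi(S)$. By the Cauchy--Schwarz inequality, the sum of $\p(y,w,x\in K_z)$ is at most $(I_qI_Q)^{1/2}$, where for $s\in\{q,Q\}$
\[
I_s:=\sum_z\E\sum_{y\in K_z\cap\Lambda_\ell}|K_z\cap(y+\Lambda_s)|^2\le\sum_{v\in s\Z^2\cap\Lambda_\ell}\ \sum_z\E|K_z\cap(v+\Lambda_{2s})|^3\lesssim s^2a(s)\,\ell^2\chi(S).
\]
In the last step we used \eqref{eq:moments}, \eqref{eq:stable}, and the bound $M(v+\Lambda_{2s})^2\lesssim s^2a(s)$, which follows from \eqref{eq:M} and \eqref{eq:boxes}. As $j$ is regular,
\[
(I_qI_Q)^{1/2}\lesssim D^{-1/8}\,\ell^2Q^2a(q)\chi(S).
\]
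So far no implicit constant depends on $D$. We take $D$ so large that the second sum is at most half of the first. Then the sum of $\p(y\con w,\ x\con z,\ y\not\con z)$ is $\gtrsim\ell^2Q^2a(q)\chi(S)$. Multiplying by $cQ^{-2-\alpha}$ and summing over regular $j$, we obtain
\begin{equation}\label{eq:first}
\sum_{y,z}\E Z\gtrsim\ell^2\chi(S)\,G .
\end{equation}

If two different pairs are counted by $Z$, then an open self-avoiding path from $y$ to $z$ traverses both, each from $w$ to $x$. By the BK inequality,
\[
\E[Z(Z-1)]\le2\sum_{j_1,j_2}\ \sum_{(w_i,x_i)\in E_{j_i}(y)}\tau(y,w_1)\,p(x_1-w_1)\,\tau(x_1,w_2)\,p(x_2-w_2)\,\tau(x_2,z),
\]
where $j_1,j_2$ are regular. Write $q_i=D^{j_i}$. The sum of $\tau(x_1,w_2)$ over $x_1\in y+\Lambda_{Dq_1}$ and $w_2\in y+\Lambda_{q_2}$ is $\lesssim q_1^2a(q_2)$. For $Dq_1\ge q_2$ this follows from \eqref{eq:boxes} by covering the first box with translates of the second. For $Dq_1<q_2$ it follows from \eqref{eq:stable} and $a(Dq_2)\lesssim a(q_2)$. Summing over the other variables gives
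\begin{equation}\label{eq:second}
\sum_{y,z}\E[Z(Z-1)]\lesssim\ell^2\chi(S)\sum_{j_1,j_2}a(q_1)\,q_1^{-2-\alpha}\cdot q_1^2a(q_2)\cdot q_2^{-\alpha}=\ell^2\chi(S)\,G^2 .
\end{equation}
By \eqref{eq:first}, \eqref{eq:second} and the Cauchy--Schwarz inequality,
\[
\sum_{y,z}\p(Z\ge1)\ge\frac{\big(\sum_{y,z}\E Z\big)^2}{\sum_{y,z}\E Z+\sum_{y,z}\E[Z(Z-1)]}\gtrsim\ell^2\chi(S)\min\{1,G\}.
\]
Together with \eqref{eq:G} and \eqref{eq:new} this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:decay}
There is a constant $c>0$ such that the following holds with $\sigma=c\gamma$. Assume \eqref{eq:hyp} and let $1\le r\le\rho\le D^N$. Let $S\ni0$ be a finite set that is disjoint from an open quarter disc of radius $\rho$ whose apex lies within distance $r$ of the origin. Then
\[
\chi(S)\lesssim(r/\rho)^\sigma\,\chi(S+\Lambda_\rho).
\]
\end{lemma}

\begin{proof}
Let $k_0$ be the least integer with $D^{k_0}\ge Dr$. Put $k_i=k_0+4\nu i$ and $t_i=\sum_{i'<i}D^{k_{i'}+3\nu}\le D^{k_i-1}$. Let $D^{k_i}\le Q\le\rho$, and consider the part of the quarter disc within distance $Q$ of the apex. Its lattice points at distance more than $2(r+t_i)$ from its boundary belong to $\Lambda_Q\setminus(S+\Lambda_{t_i})$. There are at least $(\frac\pi4-O(1/D))Q^2\ge\frac1{10}|\Lambda_Q|$ of them, provided $D$ exceeds an absolute constant, which we may assume. So whenever $D^{k_{i+1}}\le\rho$, Lemma \ref{lem:gain} applies to $S+\Lambda_{t_i}$ with $k=k_i$. By \eqref{eq:hyp}, each term of the sum in that lemma is at least $\gamma$. As $\nu\gamma\le1$,
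\[
\chi(S+\Lambda_{t_{i+1}})\ge(1+c\nu\gamma)\,\chi(S+\Lambda_{t_i}).
\]
This can be repeated at least $\frac1{4\nu}\log_D(\rho/r)-2$ times, and the total thickening is at most $\rho$.
\end{proof}

\subsection{An isoperimetric inequality with boundary effects}\label{sec:isoper}

From now on we assume that
\begin{equation}\label{eq:alpha}
1\le\alpha\le1+\gamma^2 .
\end{equation}
Then $\alpha-1\le\sigma/2$, so for all $r\ge1$
\begin{equation}\label{eq:sum}
\sum_{0<|e|\le r}p(e)\,|e|\Big(\frac{|e|}r\Big)^\sigma\lesssim r^{-\sigma}\sum_{1\le i\le r}i^{\sigma-\alpha}\lesssim\frac{r^{1-\alpha}}\gamma .
\end{equation}
Given $R\ge1$, a unit vector $u\in\R^2$ and $t\ge1$, define the thickened half-disc
\[
H_u(t)=\{x\in\Z^2:\ |x|\le4R+t,\ x\cdot u\ge-t\},\qquad\text{and let }\ h_u(t)=\chi(H_u(t)).
\]
Let $u^\perp$ be the rotation of $u$ by $\frac\pi2$. By \eqref{eq:kernel} we have $h_{u^\perp}=h_u$. Moreover,
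\begin{equation}\label{eq:halfdisc}
H_u(t)+\Lambda_s\subset H_u(t+2s)\qquad\text{and}\qquad H_u(t)\subset H_u(1)+\Lambda_{3t}.
\end{equation}
Under \eqref{eq:hyp}, we get
\begin{equation}\label{eq:hdecay}
h_u(t)\lesssim(t/t')^\sigma\,h_u(t')\qquad\text{for }1\le t\le t'\le D^N .
\end{equation}
This is trivial for $t'<3t$, and otherwise it is Lemma \ref{lem:decay} with $\rho=(t'-t)/2$.

Split the sum in Theorem \ref{theo:dct} as $\phi=\phi_{<r}+\phi_{\ge r}$, according to whether $|y-x|<r$ or $|y-x|\ge r$.

\begin{lemma}\label{lem:isoper}
Assume \eqref{eq:hyp} and \eqref{eq:alpha}. Let $1\le r\le R\le D^N$, let $u$ be a unit vector, and let $S_s=\{x\in\Z^2:|x\cdot u|\le s,\ |x\cdot u^\perp|\le s\}$. Then
\[
\frac2R\int_{R/2}^R\phi_{<r}(S_s)\,ds\lesssim\frac{r^{1-\alpha}}{\gamma R}\,h_u(r)
\qquad\text{and}\qquad
\frac2R\int_{R/2}^R\phi_{\ge r}(S_s)\,ds\lesssim\frac{r^{1-\alpha}}R\log\Big(\frac{2R}r\Big)\chi(\Lambda_{5R}).
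\]
\end{lemma}

\begin{proof}
Suppose that $x\in S_s$ and $x+e\notin S_s$. Then $x\cdot v\le s<x\cdot v+|e|$ for some $v\in\{\pm u,\pm u^\perp\}$. In this case $S_s-x\subset H_{-v}(|e|)$, and so
\[
\p(0\con x\text{ in }S_s)\le\p\big(0\con-x\text{ in }H_{-v}(|e|)\big).
\]
For fixed $x$, $e$ and $v$, the set of such $s$ has measure at most $|e|$. Summing over $x$ and $v$, we see that the edges with displacement $e$ contribute at most $\frac8R\,p(e)|e|\,h_u(|e|)$ to the average of $\phi(S_s)$. The first claim follows from \eqref{eq:hdecay} and \eqref{eq:sum}. For $r\le|e|\le R$ we use $h_u(|e|)\le\chi(\Lambda_{5R})$. The edges with $|e|>R$ contribute at most $\chi(\Lambda_{5R})\sum_{|e|>R}p(e)\lesssim R^{-\alpha}\chi(\Lambda_{5R})$.
\end{proof}

\subsection{Length and bends of the backbone}\label{sec:bends}

Throughout this subsection we assume \eqref{eq:alpha}, and we assume that \eqref{eq:hyp} holds for $N$ but fails for $N+1$. We write
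\[
R=D^N,\qquad X=\gamma R^\alpha,\qquad\chi_*=\chi(\Lambda_{DR}),\qquad\text{so that}\quad\chi_*\lesssim X .
\]
Let $T=\lfloor c_0/\gamma\rfloor$ and $r=\max\{1,RD^{-T}\}$, where $c_0\in(0,1)$ is a constant that we choose now. By \eqref{eq:alpha},
\begin{equation}\label{eq:flat}
t^{1-\alpha}\asymp R^{1-\alpha}\qquad\text{for all }t\in[r,R].
\end{equation}
So the second average in Lemma \ref{lem:isoper} is $\lesssim(T+1)\gamma$, and we fix $c_0$ such that it is at most $\frac12$. By Theorem \ref{theo:dct}, the first average is then at least $\frac12$. Since $\phi_{<1}=0$, it follows that $r=D^{N-T}>1$. It also follows that there is a constant $c_1>0$ with
\begin{equation}\label{eq:hlower}
h_u(r)\ge c_1X\qquad\text{for every unit vector }u .
\end{equation}
We will work on the scales $D^k$ with $k$ in
\[
\cK=\{k\in\Z:\ D^\nu r\le D^k\le D^{-5\nu}R\}.
\]
Note that $|\cK|\ge T/2$.

The \emph{direction} of a point $\xi\in\R^2\setminus\{0\}$ is its argument modulo $\pi$. For a unit vector $u$, a vertex $z$, an index $k\in\cK$ and an arc $I\subset\R/\pi\Z$, let $\cA_u(z,k,I)$ be the event that
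\begin{itemize}
\item $0\con z$ in $H_u(2r)$, and
\item some open self-avoiding path from $0$ to $z$ in $\Lambda_{5R}$ meets the circle $\{|\xi|=D^k\}$ in a point whose direction lies in $I$.
\end{itemize}
This event is increasing. The next lemma finds a half-plane in which the direction of a long path is not deterministic.

\begin{lemma}\label{lem:directions}
There are a constant $c_2>0$, a unit vector $u$ and a set $\cK'\subset\cK$ with $|\cK'|\gtrsim T$ with the following property. For every $k\in\cK'$ there are two arcs $I,I'\subset\R/\pi\Z$ at distance at least $c_2$ such that
\[
\sum_z\p\big(\cA_u(z,k,I)\big)\gtrsim X\qquad\text{and}\qquad\sum_z\p\big(\cA_u(z,k,I')\big)\gtrsim X .
\]
\end{lemma}

\begin{proof}
Take the product of $\p$ with counting measure on $\{z\in\Z^2:|z|>\gamma^2R\}$, and restrict it to the set where $0\con z$ in $\Lambda_{5R}$. Given the configuration and $z$, choose an open self-avoiding path from $0$ to $z$ in $\Lambda_{5R}$ uniformly at random. Call the resulting measure $\mu$. Its total mass is at most $\chi_*\lesssim X$. Let $A_u(t)$ be the event that $0\con z$ in $H_u(t)$. By \eqref{eq:hlower} and Lemma \ref{lem:upper}, for every $u$,
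\begin{equation}\label{eq:mu}
\mu(A_u(r))\ge c_1X-C(\gamma^2R)^\alpha\ge c_1X/2 .
\end{equation}
For $k\in\cK$ we have $D^k<\gamma^2R$. Let $\vartheta_k$ be the direction of the first point at which the chosen path meets $\{|\xi|=D^k\}$. Then $f=(e^{2i\vartheta_k})_{k\in\cK}$ is a unit vector in $\mathbb C^\cK$ for the norm $\|f\|^2=|\cK|^{-1}\sum_k|f_k|^2$. Let $\bar f_u$ be the mean of $f$ under the probability measure $\mu_u=\mu(\,\cdot\mid A_u(2r))$, and let $v^2=\sup_u(1-\|\bar f_u\|^2)$ be the supremum of the variances. Rotation by $\frac\pi2$ preserves $\mu$ and changes $f$ into $-f$. Hence
\[
\bar f_{u^\perp}=-\bar f_u .
\]

We claim that $v\gtrsim1$. Assume that $v\le\frac12$. By Chebyshev's inequality there is a constant $C_1$ such that the closed ball $B_u$ of radius $C_1v$ around $\bar f_u$ satisfies
\begin{equation}\label{eq:cheb}
\mu\big(A_u(2r)\cap\{f\notin B_u\}\big)\le c_1X/6 .
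\end{equation}
If $|u-u'|\le\frac r{5R}$, then $A_u(r)\subset A_u(2r)\cap A_{u'}(2r)$. By \eqref{eq:mu} and \eqref{eq:cheb}, the balls $B_u$ and $B_{u'}$ then intersect, so $\|\bar f_u-\bar f_{u'}\|\le2C_1v$. Now rotate $u$ from $e_1$ to $e_1^\perp$ in such small steps. The distance $\|\bar f_u-\bar f_{e_1}\|$ moves from $0$ to $2\|\bar f_{e_1}\|\ge1$ in steps of size at most $2C_1v$. Therefore $v>0$, and we can find $\gtrsim1/v$ pairwise disjoint balls among the $B_u$. Each of them satisfies $\mu(f\in B_u)\ge c_1X/3$. As the total mass of $\mu$ is $\lesssim X$, the claim follows.

Choose $u$ for which the variance of $f$ under $\mu_u$ is at least $v^2/2$. The variance of each coordinate is at most $1$. So the set $\cK'$ of those $k$ for which $e^{2i\vartheta_k}$ has variance at least $v^2/4$ satisfies $|\cK'|\gtrsim T$. Fix $k\in\cK'$ and divide $\R/\pi\Z$ into $n_0\ge4$ equal arcs. Call an arc $I$ \emph{heavy} if $\mu_u(\vartheta_k\in I)\ge n_0^{-3}$. If any two heavy arcs were equal or adjacent, the variance of $e^{2i\vartheta_k}$ would be $O(n_0^{-2})$. Hence, for a large enough constant $n_0$, there are two heavy arcs at distance at least $c_2=\pi/n_0$. For a heavy arc $I$, \eqref{eq:mu} gives $\sum_z\p(\cA_u(z,k,I))\ge n_0^{-3}c_1X/2$.
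\end{proof}

For $x\ne x'$, the \emph{backbone} $B(x,x')\subset\R^2$ is the union of all open self-avoiding paths from $x$ to $x'$ in $x+\Lambda_{12R}$. We measure its length with precision $r$. For each vertex $y$ fix a nearest point $[y]$ of $r\Z^2$. Let $\Gamma(z)$ be the union of the segments from $[y]$ to $[y']$, over all edges $\{y,y'\}$ of $B(0,z)$. This set is connected or empty, and every point of $B(0,z)$ lies within distance $r$ of it.

\begin{lemma}\label{lem:length}
One has $\sum_{z\ne0}\E[\len(\Gamma(z))]\lesssim RX$.
\end{lemma}

\begin{proof}
Let $V(z)$ be the set of $v\in\Z^2$ for which $v+\Lambda_r$ contains a vertex of $B(0,z)$. The vertices $y$ of the backbone give rise to $\lesssim r^{-2}|V(z)|$ different points $[y]$. The edges of length at most $r$ yield boundedly many segments at each such point, each of length at most $3r$. Therefore
\begin{equation}\label{eq:length}
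\len(\Gamma(z))\lesssim\frac{|V(z)|}r+\sum_{\substack{\{y,y'\}\text{ edge of }B(0,z)\\|y-y'|>r}}|y-y'| .
\end{equation}
We take expectations and sum over $z$. By the BK inequality, the second term contributes $\lesssim\chi_*^2\sum_{r<|e|\le40R}p(e)|e|$. The points $v\in\Lambda_r$ contribute $\lesssim r\chi_*$ to the first term.

If $v\in V(z)\setminus\Lambda_r$, then an open self-avoiding path from $0$ to $z$ enters $v+\Lambda_r$ for the first time along some edge from $a$ to $a+e$. By the BK inequality,
\[
\sum_z\sum_{v\notin\Lambda_r}\p(v\in V(z))\le\chi_*\sum_{v,a,e}\p\big(0\con a\text{ in }\Lambda_{12R}\setminus(v+\Lambda_r)\big)\,p(e),
\]
where the sum on the right is restricted to $|e|\le40R$, $a\notin v+\Lambda_r$ and $a+e\in v+\Lambda_r$. Put $v'=v-a$. For fixed $e$ there are $\lesssim r|e|$ possible values of $v'$. For fixed $e$ and $v'$, translation by $-a$ shows that the sum of the probabilities over $a$ is at most $\chi(\Lambda_{24R}\setminus(v'+\Lambda_r))$. The square $v'+[-r,r]^2$ contains a quarter disc of radius $r$ with apex $e$. So by Lemma \ref{lem:decay},
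\[
\chi\big(\Lambda_{24R}\setminus(v'+\Lambda_r)\big)\lesssim\min\{1,|e|/r\}^\sigma\chi_* .
\]
Inserting these bounds into \eqref{eq:length}, and using \eqref{eq:sum} and \eqref{eq:flat}, we get
\begin{align*}
\sum_{z\neq0}\E[\len(\Gamma(z))]&\lesssim r\chi_*+\chi_*^2\sum_{0<|e|\le40R}p(e)|e|\min\{1,|e|/r\}^\sigma\\
&\lesssim RX+X^2R^{1-\alpha}\Big(\frac1\gamma+T\Big)\lesssim RX .\qedhere
\end{align*}
\end{proof}

We say that a set $B\subset\R^2$ \emph{bends at $(v,k)$} if the part of $B$ within distance $2D^k$ of $v$ is not contained in any strip of width $c_3D^k$. The constant $c_3>0$ is chosen in the next proof and depends only on $c_2$.

\begin{lemma}\label{lem:bends}
Let $L$ be sufficiently large, and let $\gamma$ be sufficiently small in terms of $L$. Then there are $\gtrsim T$ indices $k\in\cK$ for which
\[
\sum_{x\ne x'}\p\big(B(x,x')\text{ bends at }(0,k)\big)\gtrsim X^2D^{(2-\alpha)k}\log L .
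\]
The implicit constants do not depend on $L$.
\end{lemma}

\begin{proof}
Let $u$ and $\cK'$ be as in Lemma \ref{lem:directions}. Fix an integer $k_*\ge1$ with $D^{-k_*}\le\frac14\sin c_2$. For $k\in\cK'$ write $j=k-k_*$ and $m=D^j/2$. For small $\gamma$ we have $m/L\ge Dr$.

\emph{Step 1: discarding a few scales.} Call $k$ \emph{crowded} if $\chi(H_u(4m),2m)>L^{-7}m^\alpha$. Apply Lemma \ref{lem:gain} to $S=H_u(D^{j-1})$, with $j$ in place of $k$. By \eqref{eq:halfdisc}, we have $S+\Lambda_\ell\supset H_u(4m)$ and $S+\Lambda_{D^{j+3\nu}}\subset H_u(D^{j+4\nu})$. So if $k$ is crowded, then
\[
h_u(D^{j+4\nu})\ge(1+cL^{-7})\,h_u(D^{j-1}).
\]
Both arguments lie in $[r,R]$. On this interval $h_u$ is non-decreasing and satisfies $c_1X\le h_u\le\chi_*\lesssim X$. Hence there are $\lesssim\nu L^7$ crowded indices. For small $\gamma$ this is less than $|\cK'|/2$. For the rest of the proof we fix $k\in\cK'$ that is not crowded, together with its arcs $I$ and $I'$.

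\emph{Step 2: joining two half-plane clusters.} Let
\[
U=\{y\in\Z^2:|y|\le4R+2m,\ y\cdot u>0\},\qquad
P=\Big\{(a,b)\in\Lambda_m^2:\ a\cdot u\ge\frac mL,\ b\cdot u\le-\frac mL\Big\}.
\]
For $(a,b)\in P$ we have $a+H_u(2r)\subset U$ and $b-H_u(2r)\subset-U$. For $x\in U$ and $x'\in-U$, let $Z=Z(x,x')$ be the number of $(a,b)\in P$ such that $\{a,b\}$ is open, $a\con x$ in $U$, and $b\con x'$ in $-U$. Let $Z'$ be the number of $(a,b)\in P$ such that
\begin{itemize}
\item $\{a,b\}$ is open,
\item the image of the configuration under $y\mapsto y-a$ lies in $\cA_u(x-a,k,I)$, and
\item the image of the configuration under $y\mapsto b-y$ lies in $\cA_u(b-x',k,I')$.
\end{itemize}
Then $Z'\le Z$, and so
\begin{equation}\label{eq:bonferroni}
\p(Z'\ge1)\ge\E Z'-\E[Z(Z-1)] .
\end{equation}

Let $t\in[m/L,m/100]$ be a power of $2$. There are $\gtrsim mt$ points $a\in\Lambda_{m/2}$ with $t\le a\cdot u<2t$. For each of them, the $\gtrsim t^2$ vertices $b$ within distance $t$ of $a-4tu$ satisfy $(a,b)\in P$. These pairs contribute $\gtrsim mt^{1-\alpha}\ge m^{2-\alpha}$ to the sum of $p(a-b)$ over $P$, and there are $\gtrsim\log L$ values of $t$. By the Harris inequality and Lemma \ref{lem:directions},
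\begin{equation}\label{eq:Zfirst}
\sum_{x,x'}\E Z'\gtrsim X^2\sum_{(a,b)\in P}p(a-b)\gtrsim X^2m^{2-\alpha}\log L .
\end{equation}

The edges inside $U$, the edges inside $-U$, and the edges between these two sets are independent. Also $p(a-b)^2\lesssim L^7m^{-4-2\alpha}$ on $P$. Thus
\[
\sum_{x,x'}\E[Z(Z-1)]\lesssim L^7m^{-4-2\alpha}\Big(\sum_{x\in U}\E|K_x(U)\cap\Lambda_m|^2\Big)^2 .
\]
Let $M=M(\Lambda_m\cap U)$ for percolation inside $U$. We have $U-a\subset H_u(4m)$ for all $a\in\Lambda_m$. As $k$ is not crowded, \eqref{eq:M} gives $M^2\lesssim L^{-7}m^{2+\alpha}$. By \eqref{eq:moments}, the sum in the bracket is $\lesssim Mm^2\chi_*$. Therefore
\begin{equation}\label{eq:Zsecond}
\sum_{x,x'}\E[Z(Z-1)]\lesssim X^2m^{2-\alpha}.
\end{equation}
For large $L$, \eqref{eq:bonferroni}, \eqref{eq:Zfirst} and \eqref{eq:Zsecond} give $\sum_{x,x'}\p(Z'\ge1)\gtrsim X^2D^{(2-\alpha)k}\log L$.

\emph{Step 3: the backbone bends.} It remains to show that $B(x,x')$ bends at $(0,k)$ when some pair $(a,b)$ is counted by $Z'$. There is an open self-avoiding path $\pi_0$ that runs from $x$ to $a$ in $U$, crosses $\{a,b\}$, and runs from $b$ to $x'$ in $-U$. Let $\pi_1$ be any open self-avoiding path from $a$ to $x$ in $a+\Lambda_{5R}$. Both paths stay in $x+\Lambda_{12R}$. An edge of $\pi_1$ that is not an edge of $\pi_0$ lies on a subpath of $\pi_1$ that joins two different vertices of $\pi_0$ and has no other vertex on $\pi_0$. Rerouting $\pi_0$ along this subpath gives a self-avoiding path from $x$ to $x'$. Hence $\pi_1\subset B(x,x')$. The same holds for open self-avoiding paths from $b$ to $x'$ in $b+\Lambda_{5R}$.

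So $B(x,x')$ contains three points $a$, $a+D^k\xi$ and $b+D^k\xi'$, where $\xi$ and $\xi'$ are unit vectors with directions in $I$ and $I'$. These points lie within distance $2D^k$ of the origin. Since $|a-b|\le3m\le\frac12D^k\sin c_2$, they span a triangle of area at least $\frac14D^{2k}\sin c_2$. Such a triangle does not fit into a strip of width $c_3D^k$ if $c_3=\frac1{20}\sin c_2$.
\end{proof}

\subsection{The proof of Theorems \ref{theo:volume}, \ref{theo:twopoint} and \ref{theo:cutoff}}\label{sec:final}

\begin{proposition}\label{propo:main}
There is a $\gamma=\gamma(\kappa)>0$ such that for all $1\le\alpha\le1+\gamma^2$ and all $k\ge0$,
\[
\chi(\Lambda_{D^k})\ge\gamma D^{\alpha k}.
\]
\end{proposition}

\begin{proof}
The claim is trivial for $k=0$. If it fails for some $k$, then there is an $N$ such that \eqref{eq:hyp} holds for $N$ but not for $N+1$, and we are in the setting of Section \ref{sec:bends}.

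Suppose that $B(0,z)$ bends at $(v,k)$, where $v\in\Z^2$ and $k\in\cK$. Let $Q$ be a dyadic square containing $v$ with $4D^k\le s(Q)<8D^k$. Every point of $B(0,z)$ is within distance $r\le D^{k-\nu}$ of $\Gamma(z)$, so $w_{\Gamma(z)}(Q)\ge c_3D^k-2r\gtrsim D^k$. Each square $Q$ arises in this way from at most one $k$ and from $\lesssim D^{2k}$ points $v$. By Theorem \ref{theo:jones},
\[
\sum_{k\in\cK}D^{-k}\,\big|\{v\in\Z^2:B(0,z)\text{ bends at }(v,k)\}\big|\lesssim\len(\Gamma(z)).
\]
Take expectations and sum over $z$. Translation invariance and Lemma \ref{lem:length} give
\[
\sum_{k\in\cK}D^{-k}\sum_{x\ne x'}\p\big(B(x,x')\text{ bends at }(0,k)\big)\lesssim RX .
\]
By Lemma \ref{lem:bends} and \eqref{eq:flat}, the left-hand side is
\[
\gtrsim T\,X^2R^{1-\alpha}\log L=T\gamma\cdot RX\log L\gtrsim RX\log L .
\]
Hence $\log L\le C$ for a constant $C$ that depends only on $\kappa$. Choosing first $L$ large, and then $\gamma$ small, we obtain a contradiction.
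\end{proof}

We now fix this $\gamma$ and put $\eps=\gamma^2$. From here on, constants may depend on $\gamma$, which is itself determined by $\kappa$. Let $1\le\alpha\le1+\eps$, and write $Y_R=|K_0(\Lambda_R)|$. By Proposition \ref{propo:main}, Lemma \ref{lem:upper}, \eqref{eq:moments} and \eqref{eq:M}, for all $R\ge1$,
\begin{equation}\label{eq:Y}
\E Y_R\asymp R^\alpha\qquad\text{and}\qquad\E Y_R^2\lesssim R^{1+\frac{3\alpha}2}.
\end{equation}
Since \eqref{eq:hyp} holds for every $N$, \eqref{eq:hdecay} and Lemma \ref{lem:upper} give $h_u(r)\lesssim(r/R)^\sigma R^\alpha$. Inserting this into Lemma \ref{lem:isoper} with $u=e_1$ yields
\begin{equation}\label{eq:short}
\frac2R\int_{R/2}^R\phi_{<r}(\Lambda_s)\,ds\lesssim\Big(\frac rR\Big)^{\sigma+1-\alpha}\le\Big(\frac rR\Big)^{\sigma/2}\qquad\text{for all }1\le r\le R .
\end{equation}
Thus short edges make up only a small part of the edges by which \emph{the cluster of the origin} leaves a box, even though they make up most of the boundary of the box.

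\begin{proof}[Proof of Theorem \ref{theo:volume}]
The upper bound is contained in Lemma \ref{lem:upper}. It implies that $\E[Y_R\mathbf 1_{\{Y_R<n\}}]\lesssim n^{1-\theta}=n^{\frac{2\alpha}{2+\alpha}}$. By \eqref{eq:Y}, this is at most $\frac12\E Y_R$ if $R=Cn^{\frac2{2+\alpha}}$ with $C$ large. The Cauchy--Schwarz inequality then gives
\[
\p(|K_0|\ge n)\ge\p(Y_R\ge n)\ge\frac{(\E Y_R)^2}{4\,\E Y_R^2}\gtrsim R^{\frac\alpha2-1}\asymp n^{-\theta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:twopoint}]
Write $\tau(x)=\p(0\con x)$. For the lower bound we may assume that $R=\|x\|_\infty/3\ge1$, as $\tau(x)\ge p(x)$. The boxes $\Lambda_R$ and $x+\Lambda_R$ are disjoint. Conditioning on the edges inside these two boxes gives $\tau(x)\ge\E[1-e^{-W}]$, where $W=cR^{-2-\alpha}Y_RY_R'$ and $Y_R'$ is an independent copy of $Y_R$. By \eqref{eq:Y} we have $\E W\asymp R^{\alpha-2}$ and $\E W^2\lesssim R^{\alpha-2}$. Hence
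\[
\tau(x)\ge\E\Big[\frac W{1+W}\Big]\ge\frac{(\E W)^2}{\E W+\E W^2}\gtrsim R^{\alpha-2}.
\]

For the upper bound, let $\tau^*(t)=\sup\{\tau(x):\|x\|_\infty\ge t\}$. Let $\|x\|_\infty=2R\ge2$. By the BK inequality, for every $s\in[R/2,R]$,
\begin{equation}\label{eq:simon}
\tau(x)\le\sum_{a\in\Lambda_s}\sum_{b\notin\Lambda_s}\p(0\con a\text{ in }\Lambda_s)\,p(b-a)\,\tau(x-b).
\end{equation}
Fix $\zeta\in(0,\frac12]$ and average over $s$. If $|b-a|<\zeta R$, then $\|x-b\|_\infty\ge R/2$. By \eqref{eq:short}, these terms contribute at most $C\zeta^{\sigma/2}\tau^*(R/2)$. We choose $\zeta$ such that $C\zeta^{\sigma/2}\le\frac18$. By Lemma \ref{lem:upper} and a dyadic decomposition in $|b-a|$, the remaining terms contribute
\[
\lesssim R^\alpha\sum_{i\ge0}(2^i\zeta R)^{-2-\alpha}(2^i\zeta R+R)^\alpha\lesssim R^{\alpha-2}.
\]
Thus $\tau^*(t)\le\frac18\tau^*(t/4)+Ct^{\alpha-2}$ for all $t\ge2$. Since $4^{2-\alpha}\le4$ and $\tau^*\le1$, iteration gives $\tau^*(t)\lesssim t^{\alpha-2}$.
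\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:cutoff}]
By \eqref{eq:short} there is a constant $C$ such that, with $R=Cr$, some $s\le R$ satisfies $\phi_{<r}(\Lambda_s)\le\frac12$. Fix $\beta<\beta_c$, and let $\Psi(t)=\sum_{\|x\|_\infty>t}\p_\beta^{(r)}(0\con x)$ for $t\in\R$. This is finite by Theorem \ref{theo:dct}. For $x\notin\Lambda_s$, inequality \eqref{eq:simon} holds with $\tau$ replaced by the two-point function of $\p_\beta^{(r)}$ and with the sum restricted to $|b-a|<r$. In particular $b\in\Lambda_{2R}$. Summing over $x$ and using Lemma \ref{lem:upper}, we get
\[
\Psi(-1)\le CR^\alpha+\tfrac12\Psi(-1)\qquad\text{and}\qquad\Psi(t)\le\tfrac12\Psi(t-2R)\quad\text{for }t\ge R .
\]
Hence $\Psi(t)\lesssim R^\alpha2^{-t/(2R)}$ for all $t\ge-1$. Letting $\beta\uparrow\beta_c$ finishes the proof.
\end{proof}

\end{document}
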